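\documentclass[10pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\nc{\ICoh}{\on{IndCoh}}
\nc{\QCoh}{\on{QCoh}}
\nc{\Coh}{\on{Coh}}
\nc{\Sing}{\on{Sing}}
\nc{\Ss}{\on{SS}}
\nc{\supp}{\on{supp}}
\nc{\Spec}{\on{Spec}}
\nc{\Sym}{\on{Sym}}
\nc{\Loc}{\on{Loc}}
\nc{\thick}{\on{thick}}
\nc{\Lat}{\on{Lat}}
\nc{\Hom}{\on{Hom}}
\nc{\Ind}{\on{Ind}}
\nc{\Res}{\on{Res}}
\nc{\LS}{\on{LS}}
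\nc{\pr}{\on{pr}}
\nc{\md}{\text{-}\mathsf{mod}}
\nc{\ev}{\mathrm{ev}}
\nc{\odd}{\mathrm{odd}}
\nc{\cl}{\mathrm{cl}}
\nc{\HH}{\mathbb H}
\nc{\Gm}{\mathbb G_m}
\nc{\Af}{\mathbb A}
\nc{\Tang}{\mathbb T}
\nc{\Y}{\mathcal Y}
\nc{\C}{\mathcal C}
\nc{\D}{\mathcal D}
\nc{\F}{\mathcal F}
\nc{\G}{\mathcal G}
\nc{\M}{\mathcal M}
\nc{\V}{\mathcal V}
\nc{\CO}{\mathcal O}
\nc{\CL}{\mathcal L}
\nc{\fa}{\mathfrak a}
\nc{\fb}{\mathfrak b}
\nc{\ff}{\mathfrak f}
\nc{\fg}{\mathfrak g}
\nc{\fh}{\mathfrak h}
\nc{\fm}{\mathfrak m}
\nc{\fn}{\mathfrak n}
\nc{\fp}{\mathfrak p}
\nc{\ft}{\mathfrak t}
\nc{\fz}{\mathfrak z}
\nc{\wt}{\widetilde}

\begin{document}

\title{Singular support beyond quasi-smoothness and the orbit method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arinkin and Gaitsgory defined singular support for ind-coherent sheaves on quasi-smooth stacks. We extend it to all derived algebraic stacks locally of finite presentation in characteristic zero. No bound is imposed on the amplitude of the cotangent complex, and the structure sheaf may be unbounded. The singular codirections at a point are replaced by the coadjoint orbits of a nilpotent Lie algebra, the even part of the homotopy Lie algebra.

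For $Y$ affine, we prove that the lattice of localizing subcategories of $\ICoh(Y)$ is a product, over this space of orbits, of the corresponding lattices for Weyl algebras. Closed sets of orbits cut out compactly generated subcategories. They also define colocalizations of every module over Beraldo's monoidal category $\HH(\Y)$, whenever the latter is defined.

Finally, singular support classifies the localizing subcategories of $\ICoh(Y)$ if and only if the Lie algebras above are abelian. In that case it also classifies the thick subcategories of $\Coh(Y)$. This covers all cotangent complexes of amplitude $[-2,0]$, and applies to local systems on $3$-manifolds.
\end{abstract}

\maketitle

\section{Introduction}

\ssec{Overview}

\sssec{}

On a quasi-smooth stack, an ind-coherent sheaf has a singular support: a conical set of pairs $(y,\xi)$ with $\xi \in H^{-1}(\mathbb L_y)$. This invariant, introduced in \cite{AG1} following \cite{BIK1}, enters the statement of the geometric Langlands conjecture. On affine schemes it is also a complete invariant, in the sense that it decides whether one sheaf can be built from another \cite{St1,St2,LP}.

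Beraldo \cite{Be1,Be2} traced singular support to the action of a monoidal DG category $\HH(\Y)$, a categorified ring of differential operators. This category is defined for bounded stacks with perfect cotangent complex, and its modules localize on $\Y$ in that generality. The main consequence \cite[Theorem 1.2.4]{Be2}, that every $\HH(\Y)$-module carries a theory of singular support, is obtained for quasi-smooth $\Y$.

\sssec{}

In moduli problems, quasi-smoothness is a feature of dimension two. It holds for local systems on a real surface and for coherent sheaves on an algebraic surface. In higher dimension the cotangent complex is still perfect, but it is longer, and the structure sheaf is typically unbounded. The need for singular support on the stack of local systems on a $3$-manifold is pointed out, for instance, in \cite[Remark 7.8]{Mo}.

This paper constructs singular support on every stack that is \emph{locally of finite presentation} (lfp), that is, locally almost of finite type with perfect cotangent complex. We also determine exactly how much of $\ICoh$ it sees.

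\ssec{The space of singularities} \label{ssec:Sing}

\sssec{}

Let $Y$ be an affine lfp scheme and $y$ a field-valued point. The graded space $H^*(\Tang_{Y,y}[-1])$ is a Lie algebra, the homotopy Lie algebra of $Y$ at $y$. It acts on the cohomology of the $!$-fiber of any ind-coherent sheaf. Its even part
$$
\fn_y := H^1(\Tang_{Y,y})[-2] \oplus H^3(\Tang_{Y,y})[-4] \oplus H^5(\Tang_{Y,y})[-6] \oplus \cdots
$$
is an ordinary nilpotent Lie algebra of finite dimension. If $Y$ is quasi-smooth, then $U(\fn_y)$ is a polynomial ring, and singular support is support over this ring. In general $U(\fn_y)$ is not commutative, and Kirillov's orbit method tells us what its points should be.

\sssec{}

Call a subset of the scheme $\fn_y^*$ \emph{invariant} if it is stable under the coadjoint action and under the $\Gm$-action given by the grading. We set
$$
\Sing(Y) := \{ (y,C) \; : \; y \in |Y|, \ C \subseteq \fn_y^* \text{ closed, irreducible and invariant} \}.
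$$
By the Dixmier correspondence (Section \ref{ssec:Dixmier}), the datum of $C$ is the same as that of a graded prime ideal $P \subset U(\fn_y)$. For $Y$ quasi-smooth, our $\Sing(Y)$ is the set of points of the quotient by $\Gm$ of the scheme of singularities of \cite{AG1}.

\sssec{} \label{sssec:topology}

To define a topology, represent the restriction of $\Tang_Y[-1]$ to the classical scheme $Y^\cl$ by a bounded complex $\ft$ of vector bundles. Let $Z \subseteq (\ft^\ev)^*$ be the closed subscheme of linear forms that kill $d(\ft^\odd)$. Restriction to cocycles gives linear surjections $Z_y \to \fn_y^*$. Send a point of $Z_y$ to the smallest closed invariant subset containing its image. This defines a surjection $Z \to \Sing(Y)$, and we take the quotient topology. It is noetherian. It does not depend on $\ft$, since adding an acyclic summand replaces $Z$ by a vector bundle over $Z$.

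Thus, a closed subset $N \subseteq \Sing(Y)$ is a family of closed invariant subsets $N_y \subseteq \fn_y^*$ whose preimage $\wt N \subseteq Z$ is closed.

\ssec{$W$ for Weyl}

\sssec{}

For $p=(y,P) \in \Sing(Y)$, let $W_p$ be the algebra obtained from $U(\fn_y)/P$ by inverting its nonzero homogeneous central elements. It is a Weyl algebra over a graded field, that is, a ring of differential operators on an affine space, possibly of dimension zero.

Write $\Lat(\C)$ for the lattice of localizing subcategories of a DG category $\C$, and $\Loc(X)$ for the localizing subcategory generated by $X$. Here is our main result.

\begin{thm} \label{thm:A}
Let $Y$ be an affine lfp scheme. There are continuous functors $\mu_p: \ICoh(Y) \to W_p\md$, for $p \in \Sing(Y)$, such that $\CL \mapsto (\Loc(\mu_p\CL))_p$ is an isomorphism of lattices
$$
\Lat(\ICoh(Y)) \xrightarrow{\ \simeq\ } \prod_{p \in \Sing(Y)} \Lat(W_p\md).
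$$
\end{thm}

\sssec{}

We define the \emph{singular support} of $\F \in \ICoh(Y)$ by
$$
\Ss(\F) := \{ p \; : \; \mu_p(\F) \neq 0\}.
$$
The functors $\mu_p$ involve choices, but this set does not. For any subset $N$, let $\ICoh_N(Y)$ be the localizing subcategory of sheaves with $\Ss(\F) \subseteq N$. For $Y$ quasi-smooth and $N$ closed, it is the category of \cite{AG1}. For $N$ the zero section, it is $\Loc(\omega_Y)$, which is the copy $\Upsilon_Y(\QCoh(Y))$ of $\QCoh(Y)$ when $Y$ is bounded.

Singular support commutes with smooth pullback. Hence $\Sing$, $\Ss$ and $\ICoh_N$ make sense on all lfp algebraic stacks. Closed conditions behave as in the quasi-smooth theory:

\begin{thm} \label{thm:B}
Let $\Y$ be an lfp algebraic stack and $N \subseteq \Sing(\Y)$ a closed subset, with complement $N^c$.
\begin{enumerate}
\item If $\Y$ is a quasi-compact scheme, then $\ICoh_N(\Y)$ is generated by coherent sheaves.
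\item The inclusion $\ICoh_N(\Y) \hookrightarrow \ICoh(\Y)$ has a continuous right adjoint, with kernel $\ICoh_{N^c}(\Y)$.
\item Suppose that $\Y$ is also bounded, perfect, quasi-compact and with affine diagonal, so that $\HH(\Y)$ is defined. Then every $\HH(\Y)$-module $\C$ has a colocalization $\C_N \rightleftarrows \C$, functorial in $\C$, which recovers (2) for $\C = \ICoh(\Y)$. Moreover, $\C_N \cap \C_{N'} = \C_{N \cap N'}$.
\end{enumerate}
\end{thm}

Part (3) removes the quasi-smoothness hypothesis from \cite[Theorem 1.2.4]{Be2}.

\ssec{When singular support is a complete invariant}

\begin{thm} \label{thm:C}
For an affine lfp scheme $Y$, the following are equivalent:
\begin{enumerate}
\item $\fn_y$ is abelian for every $y \in |Y|$;
\item $N \mapsto \ICoh_N(Y)$ is a bijection from subsets of $\Sing(Y)$ to localizing subcategories of $\ICoh(Y)$;
\item the lattice $\Lat(\ICoh(Y))$ is distributive.
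\end{enumerate}
If these hold, the singular supports of coherent sheaves are exactly the closed subsets of $\Sing(Y)$, and $\Ss$ gives a bijection between thick subcategories of $\Coh(Y)$ and specialization-closed subsets of $\Sing(Y)$.
\end{thm}

By (3), if some $\fn_y$ is not abelian, then no notion of support with values in the subsets of a set can classify localizing subcategories.

\sssec{}

Condition (1) holds for degree reasons when the cotangent complex has Tor-amplitude $\geq -2$. This includes $(-2)$-shifted symplectic schemes and the smooth charts of the stack of coherent sheaves on a smooth projective threefold. It also includes the charts of $\LS_G(M)$ for $\dim M \leq 3$, since at a local system $\sigma$ we have $\fn_\sigma = \bigoplus_{i \geq 1} H^{2i}(M, \on{ad}\sigma)$.

\begin{cor} \label{cor:LS}
Let $G$ be a reductive group and $M$ a connected finite CW complex of dimension $\leq 3$. The localizing subcategories of $\ICoh(\LS_G(M))$ stable under $\QCoh(\LS_G(M))$ are in bijection, via singular support, with the subsets of $\Sing(\LS_G(M))$.
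\end{cor}

Two phenomena that do not occur on quasi-smooth schemes are visible in very small examples.

\begin{example}
Let $Y = \Spec k[\alpha,\beta,\gamma]$, with $|\alpha|=|\beta|=-1$, $|\gamma|=-3$ and $d\gamma = \alpha\beta$. Then $\ICoh(Y) \simeq U\md$, where $U$ is the enveloping algebra of the Heisenberg algebra $[a,b]=c$. The space $\Sing(Y)$ consists of the graded primes of $k[a,b]$ and of one dense point $p$, for which $W_p = U[c^{-1}]$. The singular support of the coherent sheaf $U/Ua$ consists of $p$ and the primes containing $(a,c)$, so it is not closed. The sheaves $U/Ua \oplus U/Uc$ and $U/Ub \oplus U/Uc$ both have full singular support, and neither can be built from the other. At $p$ they become the delta function and the structure sheaf on the affine line.
\end{example}

\begin{example}
Let $Y = \Spec k[t,\theta,x]$, with $|t|=0$, $|\theta|=-1$, $|x|=-2$, $d\theta=0$ and $dx = t\theta$. Here $\fn_y=0$ for $t \neq 0$, while $\fn_0$ is a line. We have $Z = \Af^2$, and the zero section is dense in $\Sing(Y)$. By Theorem \ref{thm:C}, a coherent sheaf which is generically nonzero has full singular support.
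\end{example}

\ssec{Relation to earlier work}

\sssec{}

Support varieties over complete intersections go back to Avramov and to Avramov--Buchweitz \cite{AB}. For complete intersections, the classification in Theorem \ref{thm:C} is due to Stevenson \cite{St1,St2}; see also Carlson--Iyengar \cite{CI}. Liu and Pollitz \cite{LP} classified thick subcategories over Koszul complexes on regular rings, which are the local models of quasi-smooth schemes. In these works the support is taken over a commutative ring of operators of degree two. The finer way in which $\ICoh$ of a quasi-smooth scheme lies over its space of singularities is studied in \cite{AG2,BLR}.

DG algebras with a finite minimal model are studied as analogues of complete intersections by Greenlees--Hess--Shamir \cite{GHS} and Brown--Lyle \cite{BL}, who relate them to polynomial growth of Betti numbers.

\sssec{}

Our proof of Theorem \ref{thm:A} adapts Neeman's method of residue fields \cite{Ne1}, with Weyl algebras in place of fields. The ring theory that makes this possible is classical \cite{Di,NG,Mc,Co}. Supports of finitely generated modules over such enveloping algebras are studied in \cite{Si}. The main new steps are the following three:
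\begin{itemize}
\item the odd and the higher operations of the tangent Lie algebra do not affect localizing subcategories (Theorem \ref{thm:even});
\item coherent sheaves with prescribed singular support can be obtained by induction over a blow-up (Proposition \ref{prop:realization});
\item in the abelian case, singular support is stable under specialization, even though $\fn_y$ jumps with $y$ (Proposition \ref{prop:DVR}).
\end{itemize}
We do not treat the behavior of singular support under non-smooth maps.

\ssec{Conventions}

\sssec{}

The ground field $k$ is algebraically closed of characteristic zero, and $K$ denotes an extension of $k$. Schemes and stacks are derived. For $\ICoh$ we follow \cite{GR}. Gradings are cohomological. For a DG algebra $B$, we write $B\md$ for the derived DG category of DG modules. A graded module is viewed as a DG module with zero differential, and tensor products are derived. A \emph{graded field} is a nonzero commutative graded ring whose nonzero homogeneous elements are invertible. Ideals are two-sided.

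\sssec{}

A continuous functor $\Phi$ sends $\Loc(X)$ into $\Loc(\Phi X)$. We say that continuous functors $\Phi: \C \rightleftarrows \D : \Psi$ form a \emph{lattice equivalence} if
$$
\Loc(\Psi\Phi c) = \Loc(c), \qquad \Loc(\Phi\Psi d) = \Loc(d)
$$
for all objects $c$ and $d$. In that case $\CL \mapsto \Loc(\Phi\CL)$ is an isomorphism $\Lat(\C) \simeq \Lat(\D)$.

\ssec{Structure of the paper}

Section \ref{sec:even} treats modules over a Lie algebra in even degrees, and Section \ref{sec:DG} reduces DG Lie algebras to that case. Theorem \ref{thm:A} is proven in Section \ref{sec:schemes}. In Section \ref{sec:closed} we construct coherent sheaves with prescribed singular support. Section \ref{sec:abelian} proves Theorem \ref{thm:C}. Section \ref{sec:stacks} passes to stacks and to $\HH$-modules.

\section{Lie algebras in even degrees} \label{sec:even}

In this section, $\fn$ is a finite-dimensional Lie algebra over $K$, graded in positive even degrees, and $U = U(\fn)$. We decompose $U\md$ along the set $\Spec^h U$ of graded prime ideals.

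Recall that $U$ is noetherian of finite global dimension, and that $U/P$ is a domain for every prime $P$ \cite[3.7.2]{Di}. For a graded ideal $I$, let $V(I)$ be the set of graded primes containing $I$. For $P \in \Spec^h U$, let $W_P$ be the localization of $U/P$ at its nonzero homogeneous central elements.

\ssec{Unipotent bimodules}

\sssec{}

A graded $U$-bimodule is \emph{unipotent} if each of its elements is killed by $\on{ad}(\fn)^m$ for some $m$. This property is preserved by subquotients, extensions and direct sums. The bimodules $U/I$ and $W_P$ are unipotent.

\begin{lem} \label{lem:unipotent}
Let $B$ be a unipotent bimodule.
\begin{enumerate}
\item $B$ belongs to $\Loc(U)$ in the DG category of bimodules.
\item $B$ is a transfinite extension of shifts of bimodules $U/J$, with $J$ a graded ideal.
\item The only graded ideals of $W_P$ are $0$ and $W_P$. If $B$ is a $(U,W_P)$-bimodule, a $(W_P,U)$-bimodule or a $W_P$-bimodule, then it is, as such, a transfinite extension of shifts of $W_P$.
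\end{enumerate}
\end{lem}

\begin{proof}
Give $B \otimes_K U$ the diagonal left action, with $\fn$ acting on $B$ by $\on{ad}$, and the right action on the second factor. It is unipotent, it is a transfinite extension of shifts of $U$, and it surjects onto $B$. Iterating, we get a left resolution of $B$, which proves (1).

If $B \neq 0$, it has a nonzero homogeneous element $b$ commuting with $\fn$. Then $bU$ is a sub-bimodule, isomorphic to a shift of some $U/J$. This gives (2). Applied to a nonzero graded ideal of $W_P$, the same remark produces a nonzero homogeneous central element, which is a unit. Finally, if $B$ is a $(U,W_P)$-bimodule, then $bW_P$ is a sub-bimodule. The annihilator of $b$ in $W_P$ is a proper graded ideal, hence zero. The other two cases are identical.
\end{proof}

\begin{prop} \label{prop:even}
The functors $M \mapsto (W_P \otimes_U M)_P$ and $(M_P)_P \mapsto \bigoplus_P M_P$ form a lattice equivalence between $U\md$ and $\prod_P W_P\md$. In particular, $\Lat(U\md) \simeq \prod_P \Lat(W_P\md)$.
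\end{prop}

\begin{proof}
\step{1}
Let $\CL$ be the localizing subcategory of bimodules generated by all the $W_P$. We show that $\CL = \Loc(U)$. One inclusion is Lemma \ref{lem:unipotent}(1). If the other fails, choose a graded ideal $I$ maximal with $U/I \notin \CL$. By Lemma \ref{lem:unipotent}(2), $\CL$ contains every unipotent bimodule each of whose elements is killed, on one side, by a graded ideal strictly larger than $I$.

If $I$ is not prime, then $I \supseteq J_1J_2$ for graded ideals $J_i \supsetneq I$. Both $J_2/I$ and $U/J_2$ lie in $\CL$, a contradiction. If $I$ is prime, both $W_I$ and $W_I/(U/I)$ lie in $\CL$, again a contradiction. Tensoring with $M$, we conclude that $\Loc(M) = \Loc(\bigoplus_P W_P \otimes_U M)$.

\step{2}
We show that $W_Q \otimes_U W_P = 0$ for $Q \neq P$. This object lies in $\Loc(W_P)$, so its cohomology is a unipotent $(U,W_P)$-bimodule. If the cohomology is nonzero, it contains a shift of $W_P$. As it is killed by $Q$ on the left, we get $Q \subseteq P$. By symmetry, $P \subseteq Q$.

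\step{3}
Let $T$ be the endofunctor $W_P \otimes_U -$ of $W_P\md$. The finitely many nonzero bimodules $\on{Tor}_i^U(W_P,W_P)$ are unipotent. By Lemma \ref{lem:unipotent}(3), it follows that $TM \in \Loc(M)$ for all $M \in W_P\md$. Hence $T^nM \in \Loc(TM)$ for $n \geq 1$. The bar resolution expresses $M$ as a colimit of these objects, so $\Loc(TM) = \Loc(M)$.
\end{proof}

\ssec{Support}

\sssec{}

For $M \in U\md$, set $\supp M := \{P : W_P \otimes_U M \neq 0\}$. Let $\Sigma \subseteq \Spec^h U$ be stable under passing to larger primes. A graded module is \emph{$\Sigma$-torsion} if each element is killed by a graded ideal $I$ with $V(I) \subseteq \Sigma$. Such modules are stable under subquotients, extensions and sums.

\begin{lem} \label{lem:torsion}
We have $\supp M \subseteq \Sigma$ if and only if $H^*(M)$ is $\Sigma$-torsion.
\end{lem}

\begin{proof}
Objects with $\Sigma$-torsion cohomology form a localizing subcategory, which contains $W_P \otimes_U M$ for $P \in \Sigma$. This proves one implication. Conversely, let $P \notin \Sigma$. For $I \not\subseteq P$, the argument of Step 2 above gives $W_P \otimes_U U/I = 0$. Hence $\on{Tor}_*^U(W_P,-)$ vanishes on $U/I$-modules, and therefore on $\Sigma$-torsion modules. We conclude by the K\"unneth spectral sequence, which converges since $U$ has finite global dimension.
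\end{proof}

\begin{lem} \label{lem:change}
\begin{enumerate}
\item Let $K'/K$ be a field extension and $P'$ a graded prime of $U \otimes_K K'$. Then $P' \in \supp(M \otimes_K K')$ if and only if $P' \cap U \in \supp M$.
\item Let $M'$ be a module over a second such Lie algebra $\fn'$. If $P' \subset U(\fn' \times \fn)$ lies in $\supp(M' \boxtimes M)$, then $P' \cap U \in \supp M$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P = P' \cap U$. In both cases, central elements of $U/P$ remain central modulo $P'$. So there is a ring map $W_P \to W_{P'}$, and the fiber at $P'$ is obtained from $W_P \otimes_U M$ by a further tensor product. This proves (2). In case (1), the fiber is $W_{P'} \otimes_{W_P} (W_P \otimes_U M)$, and $W_{P'}$ is free over $W_P$ by Lemma \ref{lem:unipotent}(3).
\end{proof}

\sssec{}

The first assertion below is the graded form of a classical result of Dixmier and Nouaz\'e--Gabriel, see \cite[Section 4.7]{Di}.

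\begin{lem} \label{lem:Weyl}
The algebra $W = W_P$ is a Weyl algebra, with homogeneous generators, over its center $F$, which is a graded field. If $W = F$, then $\Lat(W\md)$ has two elements. Otherwise it is not distributive.
\end{lem}

\begin{proof}
We use only that $W$ is graded-simple and generated by a graded nilpotent Lie $F$-subalgebra $\fm \supseteq F$ of finite rank, and we induct on this rank. If $\fm \neq F$, choose a homogeneous $b \in \fm \smallsetminus F$ central modulo $F$. Since $b$ is not central, $[a,b]=1$ for some homogeneous $a \in \fm$. The derivations $\on{ad} a$ and $\on{ad} b$ commute and are locally nilpotent. Taylor's formula therefore gives $W = F\langle a,b \rangle \otimes_F W'$, where $W'$ is the centralizer of $a$ and $b$. The algebra $W'$ is graded-simple with center $F$. Let $\fm_0 \subset \fm$ be the centralizer of $b$. It is an ideal complementary to $Fa$, so the subalgebra $W_0$ that it generates satisfies $W = \sum_i W_0a^i$. Thus $W_0 = F[b] \otimes_F W'$, and the induction applies to $W' \simeq W_0/bW_0$.

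Every object of $F\md$ is a sum of shifts of $F$, which settles the case $W=F$. Otherwise, let $\CL_1,\CL_2,\CL_3$ consist of the modules on whose cohomology, respectively, $b$ is locally nilpotent, $a$ is invertible, $a$ is locally nilpotent. The Ore localization $W \to W[a^{-1}]$ shows that $\CL_2$ and $\CL_3$ generate $W\md$. A graded module on which $b$ is locally nilpotent is free over $K[a]$, so $\CL_1 \cap \CL_2 = \CL_1 \cap \CL_3 = 0$. However, $\CL_1$ contains $W/Wb \neq 0$.
\end{proof}

\section{DG Lie algebras} \label{sec:DG}

In this section, $\fg$ is a finite-dimensional DG Lie algebra over $K$, concentrated in degrees $\geq 1$. We show that $\Lat(U(\fg)\md)$ depends only on the even cohomology of $\fg$. No formality is assumed.

\ssec{Reduction to the even part}

\sssec{}

Let $\fz \subseteq \fg$ be the Lie subalgebra of even cocycles, $\fb \subseteq \fz$ the ideal of even coboundaries, and $\fn = \fz/\fb$. We identify $\Spec^h U(\fn)$ with $V(\fb) \subseteq \Spec^h U(\fz)$. The algebra $W_P$ is the same from both points of view.

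Let $\C \subseteq U(\fz)\md$ consist of the objects supported in $V(\fb)$. Coboundaries act by zero on the cohomology of a $\fg$-module. By Lemma \ref{lem:torsion}, restriction therefore defines a functor $\Res: U(\fg)\md \to \C$. Its left adjoint is $\Ind = U(\fg) \otimes_{U(\fz)} -$.

\begin{thm} \label{thm:even}
The functors $\Res$ and $\Ind$ form a lattice equivalence between $U(\fg)\md$ and $\C$. Consequently, the functors $W_P \otimes_{U(\fz)} -$ induce an isomorphism
$$
\Lat(U(\fg)\md) \simeq \prod_{P \in \Spec^h U(\fn)} \Lat(W_P\md).
$$
\end{thm}

We need a lemma, which is a form of proxy-smallness in the sense of \cite{DGI}.

\begin{lem} \label{lem:finite}
If $V \in U(\fg)\md$ has nonzero finite-dimensional cohomology, then $\Loc(V) = \Loc(K)$.
\end{lem}

\begin{proof}
Let $m$ be the top degree of $H^*(V)$. The sum of $V^{>m}$ and a complement to the cocycles in $V^m$ is an acyclic submodule. In the quotient, any cocycle of degree $m$ spans a trivial submodule. By induction on $\dim H^*(V)$, we get $V \in \thick(K)$.

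The graded dual $U(\fg)^*$ is a union of finite-dimensional submodules, so it lies in $\Loc(K)$. Hence $V \otimes_K U(\fg)^* \in \Loc(V)$. This tensor product is coinduced from the complex underlying $V$, so it is a nonzero sum of shifts of $U(\fg)^*$. It remains to prove that $K \in \Loc(U(\fg)^*)$.

A nonzero element $c \in \fg$ of top degree is a central cocycle. By induction on $\dim \fg$, it suffices to see that $U(\fg/Kc)^* \in \Loc(U(\fg)^*)$. If $c$ is even, it acts surjectively on $U(\fg)^*$ with kernel $U(\fg/Kc)^*$. If $c$ is odd, then $U(\fg)^*$ is free over the exterior algebra on $c$. Multiplication by $c$ then gives a periodic left resolution of $U(\fg/Kc)^*$ by shifts of $U(\fg)^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:even}]
Write $U = U(\fz)$. The differential of $\fg/\fz$ is injective on the even part. So $H^*(\fg/\fz)$ is purely odd, and $\Sym^m(\fg/\fz)$ is acyclic for $m > \dim \fg$.

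\step{1}
The PBW filtration of $\Ind(K)$ has graded pieces $\Sym^m(\fg/\fz)$. Thus $H^*(\Ind K)$ is finite-dimensional, and it is nonzero in degree zero. We have $\Ind\Res M \simeq M \otimes_K \Ind(K)$. By Lemma \ref{lem:finite}, $\Loc(\Ind\Res M) = \Loc(M)$.

\step{2}
The functor $\Res\Ind$ is $X \otimes_U -$, where $X$ is $U(\fg)$ viewed as a $U$-bimodule. Filter $X$ by the sub-bimodules $X_m = U_{\leq m}(\fg) \cdot U$. The graded pieces $\Sym^m(\fg/\fz) \otimes_K U$ are finite extensions of shifts of $U$, and $X_m \to X$ is a quasi-isomorphism for large $m$. Hence $X \in \thick(U)$ as a bimodule. It follows that $X \otimes_U -$ has a left adjoint $X^\vee \otimes_U -$, with $X^\vee \in \thick(U)$. Both functors preserve every localizing subcategory of $U\md$.

\step{3}
We claim that $X \otimes_U W_P \neq 0$ for $P \in V(\fb)$. By McConnell's theorem \cite{Mc}, the complement of a prime in the enveloping algebra of a nilpotent Lie algebra is an Ore set. The localization $U_P$ is a local ring. Its residue ring is the skew field of fractions $D$ of $W_P$.

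Suppose the claim fails. For large $m$, the differential module $X_m \otimes_U U_P$ is finite free over $U_P$, and its reduction to $D$ is acyclic. Lift a contracting homotopy to an endomorphism $h$. Then $dh+hd$ is invertible by Nakayama's lemma, so $H^*(X) \otimes_U U_P = 0$. This is absurd, since $H^*(X) = U(H^*\fg)$ contains $U(\fn)$, which surjects onto $U/P$.

\step{4}
The functor $X \otimes_U -$ kills no nonzero $M \in \C$. Indeed, choose $P \in \supp M$. The cohomology of $X \otimes_U W_P$ is a nonzero unipotent bimodule, hence free over $W_P$ on the right. So $X \otimes_U W_P \otimes_U M$ is, as a complex, a nonzero sum of shifts of $W_P \otimes_U M$. As it lies in $\Loc(X \otimes_U M)$, we get $X \otimes_U M \neq 0$.

\step{5}
Let $M \in \C$ and $\CL = \Loc(X^\vee \otimes_U X \otimes_U M)$. By Step 2, $\CL \subseteq \Loc(X \otimes_U M) \subseteq \Loc(M)$. Choose a triangle $M' \to M \to M''$ with $M' \in \CL$ and $M''$ right orthogonal to $\CL$. By adjunction, $X \otimes_U M''$ is right orthogonal to $\Loc(X \otimes_U M)$. It also lies in that category, because $M'' \in \Loc(M)$. So it vanishes, and $M''=0$ by Step 4. Thus $M \in \CL$, and $\Loc(\Res\Ind M) = \Loc(M)$.
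\end{proof}

\ssec{Support for DG Lie algebras}

\sssec{} \label{sssec:intrinsic}

For $M \in U(\fg)\md$, set $\supp M := \supp(\Res M) \subseteq \Spec^h U(\fn)$. Lemmas \ref{lem:torsion} and \ref{lem:change} carry over at once. Together with Theorem \ref{thm:even}, the former gives a description that does not mention $\fz$:

\smallskip
\noindent\emph{A prime $P$ lies in $\supp M$ if and only if $\Loc(M)$ contains an object whose cohomology is $V(P)$-torsion but not $(V(P) \smallsetminus \{P\})$-torsion.}
\smallskip

\noindent Thus, support depends only on the category $U(\fg)\md$ and on the functor $H^*$ to graded $\fn$-modules.

\section{Singular support on affine schemes} \label{sec:schemes}

In this section we prove Theorem \ref{thm:A}. We first replace the tangent Lie algebras of $Y$ by a family of finite-dimensional DG Lie algebras, to which the previous section applies.

\ssec{Maurer--Cartan charts}

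\sssec{}

Let $\fg$ be a finite-dimensional DG Lie algebra over $k$ in degrees $\geq 1$. Its \emph{Maurer--Cartan scheme} is the spectrum of the uncompleted Chevalley algebra $\Sym(\fg^*[-1])$.

\begin{lem} \label{lem:MC}
Every lfp scheme has a Zariski cover by Maurer--Cartan schemes.
\end{lem}

\begin{proof}
Locally, the algebra of functions is semi-free on finitely many generators over a smooth algebra \cite[Theorem 4.1]{BBJ}, and a smooth algebra is locally a complete intersection. So we may assume it is $A = (\Sym V,d)$, with $V$ finite-dimensional in degrees $\leq 0$. After a translation, $V \mapsto 0$ defines an augmentation. By descending induction on the degree, give the generators positive integer weights so that $d$ strictly lowers weight. This filters $A$ by finite-dimensional subcomplexes, with $\on{gr} A = (\Sym V,0)$.

Let $B$ be the Harrison bar construction of $A$, a DG Lie coalgebra in degrees $\leq -1$, with the induced filtration. Let $B' \subseteq B$ be the part of weight $\leq w$, where $w$ is the largest weight of a generator. It is a finite-dimensional DG Lie subcoalgebra. The cohomology of $\on{gr} B$ is $V[1]$, so $\on{gr} B' \to \on{gr} B$ is a quasi-isomorphism. Now consider the maps of cobar constructions
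$$
\Sym(B'[-1]) \longrightarrow \Sym(B[-1]) \longrightarrow A.
$$
The first is a quasi-isomorphism on $\on{gr}$, because the word length filtration is finite in each weight. The second is one on $\on{gr}$ by bar--cobar duality \cite{Qu}. Take $\fg = (B')^*$.
\end{proof}

\sssec{} \label{sssec:OG}

Let $Y = \Spec A$ be the Maurer--Cartan scheme of $\fg$. Let $S$ be either the spectrum of a field over $k$, or a regular scheme essentially of finite type. A map $\sigma: S \to Y$ is a Maurer--Cartan element of $\fg \otimes \CO_S$, and $\sigma^*\Tang_Y[-1]$ is represented by the DG Lie algebra
$$
\fg_\sigma := (\fg \otimes \CO_S, \ d + [\sigma,-]).
$$
Let $G_\sigma = \exp(\fg_\sigma)$. By this we mean the DG Hopf algebra $\CO(G_\sigma) = \Sym(\fg_\sigma^*) \simeq U(\fg_\sigma)^*$, with its linear differential and its Campbell--Hausdorff coproduct. Write $\ICoh(S \times Y)_\sigma$ for the category of sheaves set-theoretically supported on the graph of $\sigma$. We need the following explicit form of Koszul duality.

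\begin{lem} \label{lem:Koszul}
The functor of $!$-restriction to the graph identifies $\ICoh(S \times Y)_\sigma$ with the category of $U(\fg_\sigma)$-modules in $\QCoh(S)$. Coherent sheaves correspond to locally perfect modules. The equivalence commutes with $*$-pullback in $S$.
\end{lem}

\begin{proof}
The construction below is functorial in $S$, so let $S = \Spec R$. Since $R$ is regular, the coherent sheaves supported on the graph form the thick subcategory generated by $R$. It remains to compute the endomorphisms of $R$ over $A \otimes R$.

Translation by $\sigma$ identifies $A \otimes R$ with the Chevalley algebra of $\fg_\sigma$. This is the algebra of left-invariant forms inside the de Rham algebra $\Omega$ of $G_\sigma$ over $R$. As a graded algebra, $\Omega = A \otimes \CO(G_\sigma)$, and it lies in degrees $\leq 0$. By the Poincar\'e lemma, $\Omega$ is a semi-free resolution of $R$ over $A \otimes R$. Infinitesimal left translations give an $(A \otimes R)$-linear action of $\fg_\sigma$ on $\Omega$. The composition
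$$
U(\fg_\sigma) \longrightarrow \on{End}_{A \otimes R}(\Omega) \xrightarrow{\ \simeq\ } \Hom_{A \otimes R}(\Omega,R) = \CO(G_\sigma)^*
$$
is an isomorphism by PBW.
\end{proof}

\ssec{The structure theorem}

\sssec{}

Let $Y$ be any affine lfp scheme and $y \in Y(K)$. Let $\pr: Y_K \to Y$ be the projection. We write
$$
y^!: \ICoh(Y) \longrightarrow \ICoh(Y_K)_y
$$
for $\pr^*$ followed by local cohomology at $y$. In a Maurer--Cartan chart the target is $U(\fg_y)\md$, and the even cohomology of $\fg_y$ is $\fn_y$.

The action of $\fn_y$ on $H^*(y^!\F) = \on{Ext}^*_{Y_K}(K,\pr^*\F)$ does not depend on the chart. Indeed, by the proof above, $H^*(\fg_y)$ is the subspace of $\on{Ext}_{Y_K}^*(K,K) = \on{Tor}^{Y_K}_*(K,K)^*$ that kills $1$ and the square of the augmentation ideal. By Section \ref{sssec:intrinsic}, the set $\supp(y^!\F)$ is therefore canonical.

For $p = (y,P) \in \Sing(Y)$, take $K$ to be the residue field of $y$, choose a chart, and define
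$$
\mu_p(\F) := W_P \otimes_{U(\fz_y)} y^!\F,
$$
where $\fz_y \subseteq \fg_y$ denotes the even cocycles. So $p \in \Ss(\F)$ if and only if $P \in \supp(y^!\F)$. By Lemma \ref{lem:change}(1), for an arbitrary field-valued point $y$, the set $\supp(y^!\F)$ is the preimage of $\Ss(\F)$.

\begin{lem} \label{lem:affine-space}
Let $\D$ be a DG category, and let $\delta \in \QCoh(\Af^r)_0$ be the local cohomology of $\CO$ at the origin. Then $- \boxtimes \delta$ and $\on{id} \otimes \Gamma$ form a lattice equivalence between $\D$ and $\D \otimes \QCoh(\Af^r)_0$.
\end{lem}

\begin{proof}
The composition on $\D$ is tensor product with a nonzero complex of vector spaces. For the other composition, note that $\Loc(\delta) = \Loc(k_0)$, where $k_0$ is the skyscraper. Tensoring over $\Af^r$, we see that any object of $\D \otimes \QCoh(\Af^r)_0$ generates the same localizing subcategory as some $d \boxtimes k_0$. The composition sends this object to $d \boxtimes \delta$.
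\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For $y \in |Y|$, let $\Gamma_y$ be the endofunctor of $\ICoh(Y)$ given by localization and local cohomology at $y$. The ring $H^0(\CO_Y)$ is noetherian of finite dimension. The local-to-global principle \cite[Section 3]{BIK2} then says that the $\Gamma_y$ induce an isomorphism $\Lat(\ICoh(Y)) \simeq \prod_y \Lat(\Gamma_y\ICoh(Y))$. Let $K$ be the residue field of $y$. By Lemma \ref{lem:Koszul} and Theorem \ref{thm:even}, it suffices to prove that
\begin{equation} \label{eqn:point}
y^!: \Gamma_y\ICoh(Y) \rightleftarrows \ICoh(Y_K)_y : \pr_*
\end{equation}
is a lattice equivalence.

Choose $t: Y \to \Af^r$ whose coordinates give a transcendence basis of $K/k$. The induced map $Y_K \to Y \times \Af^r$ is a localization of an \'etale map. It sends the rational point $y$ to the point $(y,t(y))$, which has the same residue field. So it identifies the categories of sheaves concentrated at these two points. Subtracting $t$ from the second coordinate, we obtain
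$$
\ICoh(Y_K)_y \simeq \Gamma_y\ICoh(Y) \otimes \QCoh(\Af^r)_0.
$$
Under this equivalence, the functors \eqref{eqn:point} are those of Lemma \ref{lem:affine-space}.
\end{proof}

\begin{rem}
For $Y$ quasi-smooth and $N$ closed, Lemma \ref{lem:torsion} shows that $\F \in \ICoh_N(Y)$ if and only if each $H^*(y^!\F)$ is supported on $N_y$. This is the pointwise description of singular support in \cite{AG1}. Also, $y^!\omega_Y = K$ for any $Y$. So $\Ss(\omega_Y)$ is the zero section, along which the $W_p$ are fields. By Theorem \ref{thm:A}, the zero section cuts out exactly $\Loc(\omega_Y)$.
\end{rem}

\begin{lem} \label{lem:push}
Let $y \in Y(K)$, $\G \in \ICoh(Y_K)_y$ and $N \subseteq \Sing(Y)$. If $\supp \G$ maps into $N$, then $\pr_*\G \in \ICoh_N(Y)$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:A}, there is $\F \in \ICoh_N(Y)$ such that $\mu_p(\F)$ generates $W_p\md$ for all $p \in N$. If $P' \in \supp\G$ maps to $p$, the fiber of $y^!\F$ at $P'$ is $W_{P'} \otimes_{W_p} \mu_p(\F)$, which generates $W_{P'}\md$. By Theorem \ref{thm:even}, $\G \in \Loc(y^!\F) \subseteq \Loc(\pr^*\F)$. Hence $\pr_*\G \in \Loc(\F \otimes_k K) = \Loc(\F)$.
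\end{proof}

\section{Closed conditions} \label{sec:closed}

In this section we prove Theorem \ref{thm:B}(1). On a quasi-smooth scheme, generators of $\ICoh_N$ are obtained as cones of Hochschild cohomology classes. In general, the ideals that define $N$ need not be generated by central elements. We use induced modules instead, and control their support by the orbit method.

\ssec{The Dixmier correspondence} \label{ssec:Dixmier}

\sssec{}

Let $\fn$ be a finite-dimensional nilpotent Lie algebra over an algebraically closed field $K$. For $\xi \in \fn^*$, choose a polarization $\fp$, and let $I(\xi)$ be the annihilator of $\Ind_\fp^\fn \xi$. We use the following theorem of Dixmier and Conze, see \cite[Chapter 6]{Di}, \cite{Co}, and also \cite{Ma}.

\smallskip
\noindent\emph{The ideal $I(\xi)$ does not depend on $\fp$, and $\xi \mapsto I(\xi)$ is a homeomorphism from the space of coadjoint orbits to the space of primitive ideals of $U(\fn)$.}
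\smallskip

For an ideal $I$, put $\V(I) = \{\xi : I \subseteq I(\xi)\}$. Semiprime ideals of $U(\fn)$ are intersections of primitive ones. So $\V$ is an inclusion-reversing bijection from semiprime ideals to closed unions of orbits, and primes correspond to irreducible sets. By construction, it is compatible with surjections of Lie algebras and with automorphisms, including semilinear ones. Hence it commutes with field extensions and descends to arbitrary $K$. If $\fn$ is graded, then graded ideals correspond to $\Gm$-stable sets.

We need two further properties. The first is classical.

\begin{lem} \label{lem:induction}
Let $K$ be algebraically closed, $\fh \subseteq \fn$ a subalgebra and $\Sigma \subseteq \fh^*$ a subset. If an $\fh$-module $T$ is killed by $\bigcap_{\eta \in \Sigma} I(\eta)$, then $\Ind_\fh^\fn T$ is killed by $\bigcap_{\xi|_\fh \in \Sigma} I(\xi)$.
\end{lem}

\begin{proof}
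Inducing in stages, we may assume that $\fh$ is an ideal of codimension one. The annihilator of $\Ind_\fh^\fn T$ is the largest ideal contained in $U(\fn) \cdot \on{Ann}(T)$. So it suffices to treat $\Sigma = \{\eta\}$ and $T = \Ind_\fp^\fh \eta$, for one polarization $\fp$.

The form $\xi([-,-])$ is the same for all extensions $\xi$ of $\eta$. Vergne's construction, applied to a flag of ideals through $\fh$, thus gives a common polarization $\fp'$ of these extensions such that $\fp = \fp' \cap \fh$ polarizes $\eta$. If $\fp' = \fp$, the annihilator of $\Ind_\fh^\fn T$ is $I(\xi)$. Otherwise, $\Ind_\fp^{\fp'}\eta$ is a polynomial ring in one variable, which embeds in the product of the characters $\xi|_{\fp'}$. Since $U(\fn)$ is free over $U(\fp')$, the module $\Ind_\fh^\fn T$ embeds in $\prod_\xi \Ind_{\fp'}^\fn \xi$.
\end{proof}

\begin{lem} \label{lem:family}
Let $R$ be a finitely generated $k$-domain, with generic point $\eta$. Let $\fa$ be a nilpotent Lie algebra over $R$, finite projective as a module. Let $P \subset U(\fa_\eta)$ be a prime, $\wt P$ its preimage in $U_R(\fa)$, and $\wt P_s$ the ideal generated by the image of $\wt P$ in $U(\fa_s)$. Then $\bigsqcup_s \V(\wt P_s)$ is the closure of $\V(P)$ in the total space of $\fa^*$.
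\end{lem}

\begin{proof}
Let $\ff = \ff_1 \times \ff_2$, where $\ff_1 \subset R$ is the abelian Lie algebra spanned by finitely many algebra generators, and $\ff_2 \subset \fa$ is the Lie $k$-algebra generated by finitely many module generators. Then $\ff$ is nilpotent and finite-dimensional. The map $U(\ff) \to U_R(\fa)$ is surjective, and the total space of $\fa^*$ is a closed union of orbits in $\ff^*$.

The primitive ideal for $\ff$ attached to a geometric point $(s,\xi)$ of $\fa^*$ is the preimage of $I(\xi) \subset U(\fa_s)$. Conversely, $\ff_1$ acts by scalars on any primitive quotient over an algebraically closed field. So every primitive ideal containing the kernel of $U(\ff) \to U_R(\fa)$ is of this form. Therefore $\bigsqcup_s \V(\wt P_s) = \V(P^\sharp)$, where $P^\sharp \subset U(\ff)$ is the preimage of $P$. Since $U(\ff)/P^\sharp$ is a domain, this set is closed and irreducible. Its fiber over $\eta$ is $\V(P)$, which is nonempty, hence dense.
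\end{proof}

\ssec{Coherent generators}

\begin{prop} \label{prop:realization}
Let $Y$ be a Maurer--Cartan scheme, $N \subseteq \Sing(Y)$ a closed subset, and $p = (y,P) \in N$. There is $\F \in \Coh(Y)$ such that $\Ss(\F) \subseteq N$ and $\mu_p(\F)$ generates $W_p\md$.
\end{prop}

\begin{proof}
\step{1}
The graded subspace $\fz_y \subseteq \fg_y^\ev$ defines a rational map from the closure of $y$ to a product of Grassmannians. Let $S$ be a resolution of singularities of the closure of its graph, with generic point $\eta$. We get a proper map $\sigma: S \to Y$, birational onto the closure of $y$, and a graded subbundle $\fa \subseteq \fg_\sigma^\ev$ with $\fa_\eta = \fz_y$. It is a Lie subalgebra killed by the differential, since this is so generically. At a special point $s$, the fiber $\fa_s$ may be smaller than the space $\fz_s$ of all even cocycles of $\fg_s$.

View $P$ as a prime of $U(\fz_y)$, and let $\wt P$ be its preimage in $U_S(\fa)$. Set
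$$
Q := U_S(\fa)/\wt P, \qquad M := U(\fg_\sigma) \otimes_{U_S(\fa)} Q.
$$
Locally on $S$, the ring $U_S(\fa)$ is noetherian of finite global dimension. So $Q$ and $M$ are locally perfect. By Lemma \ref{lem:Koszul}, $M$ corresponds to a coherent sheaf $\M$ on $S \times Y$, supported on the graph of $\sigma$. The graph is proper over $Y$, so the pushforward $\F$ of $\M$ to $Y$ is coherent.

\step{2}
The localization of $\F$ at $y$ is $\pr_*\M_\eta$. By \eqref{eqn:point}, $y^!\F$ generates the same localizing subcategory as $M_\eta = \Ind(U(\fz_y)/P)$. By Theorem \ref{thm:even}, its restriction to $\fz_y$ generates $\Loc(U(\fz_y)/P)$, which contains $W_P$. Hence $\mu_p(\F)$ generates $W_p\md$.

\step{3}
Fix $s \in S$, viewed as a field-valued point of $Y$, and let $N_s \subseteq \fn_s^*$ be the corresponding fiber of $N$. We claim that
\begin{equation} \label{eqn:estimate}
\{ \xi \in \fn_s^* \; : \; \xi|_{\fa_s} \in \V(\wt P_s) \} \subseteq N_s.
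\end{equation}
Consider the preimage of $\bigsqcup_s \V(\wt P_s)$ under the surjection of vector bundles $S \times (\fg^\ev)^* \to \fa^*$. By Lemma \ref{lem:family}, it is the closure of its generic fiber. That fiber is the preimage of $\V(P) \subseteq \fn_y^*$ in $Z_y$, so it lies in $\wt N$. Since $\wt N$ is closed in $Y^\cl \times (\fg^\ev)^*$, the whole preimage maps into $\wt N$. Given $\xi$ in the left side of \eqref{eqn:estimate}, view it as a form on $\fz_s$ and extend it to $\fg_s^\ev$. The extension lies over $\wt N$, so $\xi \in N_s$.

\step{4}
Let $J \subseteq U(\fn_s)$ be the graded semiprime ideal with $\V(J) = N_s$. We show that $\supp M_s \subseteq V(J)$. The derived fiber $M_s$ is induced from the $\fa_s$-module $Q_s$. By Step 2 in the proof of Theorem \ref{thm:even}, its restriction to $\fz_s$ lies in $\Loc(U(\fz_s) \otimes_{U(\fa_s)} Q_s)$. Hence
$$
\supp M_s \subseteq \supp \big( U(\fn_s) \otimes_{U(\fa_s)} Q_s \big).
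$$
Let $\fh$ be the image of $\fa_s$ in $\fn_s$, and $Q' = U(\fh) \otimes_{U(\fa_s)} Q_s$. The cohomology of $Q_s$ is killed by $\wt P_s$. So $\supp Q'$ lies in $V(I)$, where $I \subseteq U(\fh)$ is the radical of the image of $\wt P_s$. By Lemma \ref{lem:torsion}, $H^*(Q')$ is a union of finite extensions of modules killed by $I$. Induction from $\fh$ to $\fn_s$ is exact. By Lemma \ref{lem:induction} and \eqref{eqn:estimate}, the cohomology of $U(\fn_s) \otimes_{U(\fh)} Q'$ is $V(J)$-torsion, as required.

\step{5}
The sheaf $\CO_S$ lies in the localizing subcategory generated by the residue fields of $S$. Hence $\F$ lies in the localizing subcategory generated by the objects $\pr_*\M_s$, for $s \in S$. These belong to $\ICoh_N(Y)$ by Step 4 and Lemma \ref{lem:push}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(1)]
For a Maurer--Cartan scheme, the sheaves of Proposition \ref{prop:realization} generate $\ICoh_N(Y)$ by Theorem \ref{thm:A}. In general, we use the standard induction on the number of charts. Let $Y = Y_1 \cup Y_2$, where the result is known for $Y_1$, and $Y_2$ is a Maurer--Cartan chart. Let $N'$ be the part of $N$ over the closed set $Y \smallsetminus Y_1$.

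The kernel of restriction from $\ICoh_N(Y)$ to $Y_1$ is $\ICoh_{N'}(Y_2)$, which is generated by coherent sheaves. Moreover, $\ICoh_N(Y_1 \cap Y_2)$ is the quotient of $\ICoh_N(Y_2)$ by this kernel. Let $\F \in \ICoh_N(Y_1)$ be coherent. By the Thomason--Neeman localization theorem \cite{Ne2}, the restriction of $\F \oplus \F[1]$ to $Y_1 \cap Y_2$ extends to a coherent object of $\ICoh_N(Y_2)$. So $\F \oplus \F[1]$ extends to a coherent object of $\ICoh_N(Y)$. These extensions, together with the kernel, generate.
\end{proof}

\section{The abelian case} \label{sec:abelian}

In this section we prove Theorem \ref{thm:C}. The main point is that singular supports of coherent sheaves are closed. The difficulty is that an element of $\fn_y$ need not extend to nearby points. We get around it by testing against exponential functions on $G_\sigma$, which do vary in families.

\ssec{Exponential modules}

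\sssec{}

Let $\fg$ be as in Section \ref{sec:DG}, and assume that $\fn$ is abelian. Then each $W_P$ is a graded field. Supports of right modules are defined as for left ones. For a right module $V$ and a left module $M$, we have
\begin{equation} \label{eqn:pairing}
V \otimes_{U(\fg)} M \neq 0 \quad \Longleftrightarrow \quad \supp V \cap \supp M \neq \emptyset.
\end{equation}
Indeed, the left side depends only on $\Loc(M)$. So we may replace $M$ by the objects $\Ind(W_P \otimes_{U(\fz)} M)$, whose tensor product with $V$ is $(V \otimes_{U(\fz)} W_P) \otimes_{W_P} (W_P \otimes_{U(\fz)} M)$.

\sssec{}

Let $\sigma: \Spec R \to Y$ be as in Section \ref{sssec:OG}, and let $\xi = \sum_i \xi_{2i}$ be a linear form on $\fg_\sigma^\ev$ that kills coboundaries. Let $u$ be a variable of degree $2$. Then $\phi = \sum_i u^i\xi_{2i}$ is a cocycle of degree zero in $\CO(G_\sigma)[u^{\pm 1}]$. The left and right actions of $\fg_\sigma$ on $\CO(G_\sigma) = U(\fg_\sigma)^*$ are by vector fields. Replacing each such vector field $v$ by $v + v(\phi)$, we get a DG bimodule over $U(\fg_\sigma)$,
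$$
E := \CO(G_\sigma)[u^{\pm 1}] \cdot e^\phi.
$$
Its formation commutes with base change. When $R=K$ is a field and $\fn$ is abelian, let $P(\xi) \subset \Sym \fn$ be the graded prime generated by the homogeneous polynomials that vanish at $\xi$.

\begin{lem} \label{lem:exp}
Let $R = K$, with $\fn$ abelian. For $a \in \fn$ of degree $2i$, acting on either side, the operator $a - u^i\xi(a)$ is locally nilpotent on $H^*(E)$. Moreover, $\supp E = \{P(\xi)\}$.
\end{lem}

\begin{proof}
Write $\pi = H^*(\fg_\sigma)$. Then $H^*(E) = \CO(\exp \pi)[u^{\pm 1}] \cdot e^\phi$. The ideal $J$ generated by the odd coordinates is nilpotent, and it is preserved by the vector field $v_a$. Modulo $J$ we get functions on the abelian group $\exp \fn$, so $v_a(\phi) \equiv u^i\xi(a)$ modulo $J$. Hence $a - u^i\xi(a)$ acts on the graded pieces of the $J$-adic filtration as $v_a$. This is locally nilpotent, because $v_a$ raises the degree and $\CO(\exp\pi)$ lies in degrees $\leq 0$.

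It follows that a homogeneous $f \in \Sym\fn$ acts on $H^*(E)$ locally nilpotently if $f \in P(\xi)$, and invertibly otherwise. Now $U(\fn)$ is obtained from $U(\fz)$ by successively dividing by central non-zero-divisors. So $E \otimes_{U(\fz)} U(\fn)$ lies in $\thick(E)$ as a $\fz$-module, and the same dichotomy holds on its cohomology. This object is a DG module over the commutative ring $\Sym\fn$, so its fiber at any graded prime other than $P(\xi)$ vanishes. Finally, $E \neq 0$.
\end{proof}

\begin{prop} \label{prop:DVR}
Let $R$ be a discrete valuation ring, with generic point $\eta$ and closed point $0$. Suppose that both fibers of $\fg_\sigma$ have abelian even cohomology. Let $M$ be a perfect $U(\fg_\sigma)$-module. If $P(\xi_\eta) \in \supp M_\eta$, then $P(\xi_0) \in \supp M_0$.
\end{prop}

\begin{proof}
\step{1}
Let $\fa \subseteq \fg_\sigma$ be the Lie $R$-algebra of even cocycles. Its commutators are generically coboundaries, so $\xi$ kills them. Thus $a \mapsto u^i\xi(a)$, for $a$ of degree $2i$, is a character of $\fa$. Subtract this character from the left action of $\fa$ on $E$, and let
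$$
V := C_*(\fa;E)
$$
be the Chevalley homology complex of the resulting action. It is a right $U(\fg_\sigma)$-module, and as such it is a finite extension of shifts of $E$.

By Lemma \ref{lem:exp}, $\supp V_0 \subseteq \{P(\xi_0)\}$ and $\supp V_\eta \subseteq \{P(\xi_\eta)\}$. By the same lemma and Lemma \ref{lem:torsion}, the support of $E_\eta$ for the modified action of $\fa_\eta$ is the augmentation ideal. Hence $V_\eta \neq 0$.

\step{2}
Let $t$ be a uniformizer. Call a graded $R[u^{\pm 1}]$-module $T$ \emph{almost finite} if $t^cT$ is finitely generated for some $c$. Such modules are stable under subquotients and extensions. We claim that $H^*(V)$ is almost finite. By the finite filtration of $V$, it suffices to prove this for the Lie algebra homology $H_*(\fa;H^*(E))$.

As a complex, $\fg_\sigma = \pi \oplus \tau$, where $\pi$ is free with zero differential and some $t^c$ is null-homotopic on $\tau$. We identify $\pi$ with the Lie algebra $H^*(\fg_\sigma)/\text{torsion}$. In characteristic zero, $t^c$ is null-homotopic on $\Sym^m(\tau^*)$ for every $m \geq 1$. So the torsion of $H^*(E)$ is killed by $t^c$, and it contributes an almost finite module.

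The quotient by torsion is $\Sym_R(\pi^*)[u^{\pm 1}] \cdot e^\phi$. On it, $\fa$ acts through its abelian quotient $\pi^\ev$. Filter it by powers of the ideal of odd coordinates, and then filter each graded piece by the total degree of the odd coordinates. As in Lemma \ref{lem:exp}, this is a finite $\fa$-stable filtration. Its pieces are finite sums of shifts of $\Sym_R((\pi^\ev)^*)[u^{\pm 1}]$, on which $\pi^\ev$ acts by constant vector fields.

The homology of $\fa$ with coefficients in such a piece is finitely generated. Indeed, the homology of the kernel of $\fa \to \pi^\ev$ is a finite $R$-module, filtered by trivial $\pi^\ev$-modules. So we conclude by the Hochschild--Serre spectral sequence and the polynomial Poincar\'e lemma.

\step{3}
Set $T = V \otimes_{U(\fg_\sigma)} M$. Since $M$ is perfect, $H^*(T)$ is almost finite. Suppose that $P(\xi_0) \notin \supp M_0$. By \eqref{eqn:pairing}, $T_0=0$, so $t$ acts invertibly on $H^*(T)$. Then $H^*(T)$ is finitely generated, hence zero by Nakayama's lemma in each degree. Applying \eqref{eqn:pairing} at $\eta$, we find $P(\xi_\eta) \notin \supp M_\eta$.
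\end{proof}

\ssec{The classification}

\begin{proof}[Proof of Theorem \ref{thm:C}]
If every $\fn_y$ is abelian, then every $W_p$ is a graded field, and (2) follows from Theorem \ref{thm:A}. Clearly (2) implies (3). If some $\fn_y$ is not abelian, then $W_p$ is noncommutative for $p = (y,(0))$. In that case (3) fails by Theorem \ref{thm:A} and Lemma \ref{lem:Weyl}.

Assume (1) from now on, and let $\F \in \Coh(Y)$. We show that $\Ss(\F)$ is closed. This is local, so let $Y$ be a Maurer--Cartan scheme. Let $\Sigma \subseteq Z$ be the preimage of $\Ss(\F)$.

\step{1}
The set $\Sigma$ is stable under specialization. Indeed, a nontrivial specialization in $Z$ is realized by a map $(\sigma,\xi): \Spec R \to Z$, with $R$ a discrete valuation ring essentially of finite type. Pull $\F$ back to $\Spec R \times Y$, and tensor it with the Koszul complex on the functions $x - \sigma(x)$, where $x$ runs over the coordinates of degree zero. The result is coherent and supported on the graph of $\sigma$, so it is a perfect $U(\fg_\sigma)$-module $M$. At either point $s$ of $\Spec R$, we have $\Loc(M_s) = \Loc(\sigma(s)^!\F)$. Now apply Proposition \ref{prop:DVR}.

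\step{2}
The vector group $(\fg^\odd)^*$ acts on $Z$ by $\xi \mapsto \xi + \lambda \circ d_y$, where $d_y$ is the differential of $\fg_y$. Its orbits are the fibers of the maps $Z_y \to \fn_y^*$. Since coadjoint actions are trivial, closed subsets of $\Sing(Y)$ correspond to closed subsets of $Z$ stable under this group and $\Gm$. The closure of a stable subset is stable. So the preimage of $\overline{\{p\}}$ is the closure of the preimage of $p$, and hence the closure of a single point over $p$. By Step 1, $\overline{\{p\}} \subseteq \Ss(\F)$ for each $p \in \Ss(\F)$.

\step{3}
By (2) and Theorem \ref{thm:B}(1), $\F$ lies in the localizing subcategory generated by the coherent sheaves whose singular support is contained in some $\overline{\{p\}}$, with $p \in \Ss(\F)$. A compact object in the localizing subcategory generated by a set of compact objects lies in the thick subcategory generated by finitely many of them \cite{Ne2}. So $\Ss(\F)$ is contained in a finite union of such closures. By Step 2 it equals this union, and so it is closed.

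\step{4}
Let $Y$ be arbitrary again, and $N$ closed. By Step 2 and noetherianity, $N$ is the closure of finitely many points. By Theorem \ref{thm:B}(1), each of them lies in the singular support of a coherent object of $\ICoh_N(Y)$. The direct sum of these objects has singular support $N$. It follows that the singular supports of thick subcategories of $\Coh(Y)$ are exactly the specialization-closed sets. Finally, a thick subcategory $\mathcal T$ equals $\Loc(\mathcal T) \cap \Coh(Y)$. By (2), it is determined by its singular support.
\end{proof}

\section{Stacks and $\HH$-modules} \label{sec:stacks}

In this last section, we check that singular support is local in the smooth topology. We then complete the proof of Theorem \ref{thm:B} and deduce Corollary \ref{cor:LS}.

\ssec{Smooth descent}

\sssec{}

Let $f: X \to Y$ be a smooth map of affine lfp schemes. On $X^\cl$, the complex $\Tang_X$ is the sum of $f^*\Tang_Y$ and a vector bundle in degree zero. So $\fn_x \simeq \fn_{f(x)}$ for every field-valued point $x$, and we get a continuous map $\Sing(X) \to \Sing(Y)$.

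\begin{lem} \label{lem:smooth}
For $\F \in \ICoh(Y)$, the set $\Ss(f^!\F)$ is the preimage of $\Ss(\F)$.
\end{lem}

\begin{proof}
Let $x \in X(K)$ have image $y$. The formal completion of $X_K$ at $x$ is the product of that of $Y_K$ at $y$ with a formal polydisc. By Lemma \ref{lem:affine-space}, the $!$-pullback $\ICoh(Y_K)_y \to \ICoh(X_K)_x$ is part of a lattice equivalence. It sends $y^!\F$ to $x^!f^!\F$, and it preserves cohomology as a module over $\fn_x \simeq \fn_y$. In particular, it matches the subcategories defined by torsion conditions on cohomology. Conclude by Section \ref{sssec:intrinsic}.
\end{proof}

\sssec{}

For an lfp algebraic stack $\Y$, define $\Sing(\Y)$ as the colimit of the spaces $\Sing(S)$ over affine schemes $S$ smooth over $\Y$, with smooth transition maps. For $\F \in \ICoh(\Y)$, let $\Ss(\F)$ be the subset whose preimage in each $\Sing(S)$ is the singular support of $\F|_S$. We use the same letter for a subset of $\Sing(\Y)$ and its preimages.

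\begin{proof}[Proof of Theorem \ref{thm:B}(2)]
Let first $\Y=S$ be affine. By part (1), the right adjoint is continuous. So each $\F$ sits in a triangle
\begin{equation} \label{eqn:triangle}
e_N\F \longrightarrow \F \longrightarrow e'_N\F,
\end{equation}
where $e_N$ and $e'_N$ are continuous, $e_N\F \in \ICoh_N(S)$, and $e'_N\F$ lies in the right orthogonal. This orthogonal is localizing and meets $\ICoh_N(S)$ in zero. By Theorem \ref{thm:A}, it is contained in $\ICoh_{N^c}(S)$. Conversely, if $\Ss(\F) \subseteq N^c$, then \eqref{eqn:triangle} gives $\Ss(e_N\F) \subseteq N \cap N^c$, so $e_N\F=0$. Thus the orthogonal is $\ICoh_{N^c}(S)$.

By Lemma \ref{lem:smooth}, smooth pullbacks preserve both subcategories, so they commute with $e_N$. The case of a stack follows by passing to the limit over its charts.
\end{proof}

\ssec{The $\HH$-action}

\sssec{}

Let $S$ be affine, bounded and lfp. We recall from \cite{Be2} that $\HH(S)$ is a full monoidal subcategory of $\ICoh(S \times S) \simeq \on{End}(\ICoh(S))$. It is the category of modules over the Hochschild cochains of $S$, that is, $\HH(S) = \Loc(\on{id})$. For a map $f: S \to T$, the transfer bimodule $\HH_{S \to T}$ is likewise the category of functors $\ICoh(T) \to \ICoh(S)$ generated by $f^!$.

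\begin{proof}[Proof of Theorem \ref{thm:B}(3)]
We first show that $e_N \in \HH(S)$. View $e_N \to \on{id} \to e'_N$ as a triangle in $\ICoh(S \times S)$. The first term lies in the localizing subcategory generated by the objects $\F \boxtimes \G$ with $\Ss(\G) \subseteq N$. The same holds for the third term with $N^c$ in place of $N$. By Lemma \ref{lem:change}(2), these two terms have disjoint singular supports. Hence, for every $p \in \Sing(S \times S)$, the object $\mu_p(e_N)$ is either zero or isomorphic to $\mu_p(\on{id})$. Theorem \ref{thm:A}, applied to $S \times S$, gives $e_N \in \Loc(\on{id})$.

Thus $e_N$ is an idempotent coalgebra in $\HH(S)$, and it acts on any module $\C$ as a colocalization. Let $\C_N$ be its essential image. We have $\Ss(e_N\F) = \Ss(\F) \cap N$, so $e_Ne_{N'} \simeq e_{N \cap N'}$. This proves the assertion for affine schemes.

Now let $\C$ be an $\HH(\Y)$-module. By $\HH$-affineness and smooth descent \cite[Theorems 6.5.1 and 6.1.2]{Be2}, $\C$ is the limit of $\HH(S)$-modules $\C_S$ over the smooth charts of $\Y$. Here $\C_S \simeq \HH_{S \to T} \otimes_{\HH(T)} \C_T$ for each smooth $f: S \to T$ over $\Y$, and the transition functor is $c \mapsto f^! \otimes c$. We have seen that $f^!e_N \simeq e_Nf^!$, compatibly with the maps to $f^!$. So the colocalizations of the $\C_S$ pass to the limit.
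\end{proof}

\ssec{Quotient stacks}

\sssec{}

For $M$ as in Corollary \ref{cor:LS}, the stack $\LS_G(M)$ is the quotient by $G$ of the affine lfp scheme of local systems framed at a point. So the corollary is a special case of the following result.

\begin{prop}
Let a reductive group $G$ act on an affine lfp scheme $Y$ for which all the $\fn_y$ are abelian. Then singular support gives a bijection between localizing subcategories of $\ICoh(Y/G)$ stable under $\QCoh(Y/G)$ and subsets of $\Sing(Y/G)$.
\end{prop}

\begin{proof}
Let $q: Y \to Y/G$ be the quotient map. Along smooth maps, $*$-pullback and $!$-pullback differ by a shifted line bundle, so Lemma \ref{lem:smooth} applies to both. Each $\ICoh_N(Y/G)$ is stable under $\QCoh(Y/G)$, since on an affine chart every localizing subcategory is stable under $\QCoh$.

Let $\CL$ be a stable localizing subcategory with singular support $N$, and let $\Ss(\F) \subseteq N$. By Theorem \ref{thm:C}, $q^*\F \in \Loc(q^*\CL)$. Since $q_*q^*$ is tensor product with $q_*\CO_Y$, we get $q_*q^*\F \in \CL$. As $G$ is reductive, $\F$ is a direct summand of this object. So $\CL = \ICoh_N(Y/G)$.

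It remains to see that every subset $N$ occurs. By Theorem \ref{thm:C}, there is $\G \in \ICoh(Y)$ whose singular support is the preimage of $N$. Its pullbacks along the two maps $\on{act},\pr: G \times Y \to Y$ have the same singular support, so they generate the same localizing subcategory. Applying $\pr_*$, we find $\Loc(q^*q_*\G) = \Loc(\G \otimes_k \CO(G)) = \Loc(\G)$. Therefore $\Ss(q_*\G) = N$.
\end{proof}

\end{document}
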